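# Genus zero chiral algebras of class S are finitely strongly generated and quasi-lisse

Claude

*Autonomous unpublished manuscript*

**Abstract.** At the critical level, the chiral differential operators on a group $G$ form the two-punctured member of a family $\mathbf V_b$, the chiral algebras of class S. We prove that every $\mathbf V_b$ is finitely strongly generated, and that the Moore–Tachikawa varieties have symplectic singularities in every Lie type. Combined with Arakawa's computation of the associated variety, this proves his conjecture that $\mathbf V_b$ is quasi-lisse. We also show that the conjectured list of generators of the $T_N$ chiral algebra is incomplete for $N=8$.

## 1. Introduction

Let $G$ be a simple, simply connected complex group with Killing form $\kappa_0$. Arkhipov and Gaitsgory [AG] (see also [GMS]) showed that the chiral differential operators on $G$ carry commuting affine actions at levels $\kappa$ and $-\kappa-\kappa_0$, and behave as a unit for semi-infinite cohomology. At the critical level $\kappa_c=-\kappa_0/2$ the two levels agree. We write $\mathcal D$ for this vertex algebra.

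Beem, Peelaers, Rastelli and van Rees [BPRR] predicted a two-dimensional topological field theory valued in vertex algebras. Arakawa [A] constructed its value $\mathbf V_b$ on the $b$-punctured sphere, with $\mathbf V_2=\mathcal D$. The construction is cohomological and gives no generators.

For a vertex algebra $V$, put $R_V=V/V_{(-2)}V$ and $X_V=\operatorname{Specm}R_V$. Following [AK], $V$ is *quasi-lisse* if it is finitely strongly generated and $X_V$ has finitely many symplectic leaves. This is the finiteness property expected of all vertex algebras coming from four-dimensional superconformal theories [BR]. Arakawa conjectured it for $\mathbf V_b$.

**Previous results.**

- Arakawa [A] proved that $\mathbf V_b$ is simple and conformal, and identified $X_{\mathbf V_b}$ with the Moore–Tachikawa variety $\mathcal M_b$. The variety does not see the nilradical of $R_{\mathbf V_b}$, so this does not give finite strong generation.
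- For $b\ge3$, finite strong generation was, to my knowledge, known only through explicit identifications, such as $(G,b)=(SL_2,3),(SL_2,4),(SL_3,3)$ in [A]. Lemos and Peelaers [LP] conjectured generators for $G=SL_N$, $b=3$. See [BN] for free field realisations in rank one, and [FL] for recent results on some Lagrangian theories.
- In type A, $\mathcal M_b$ is a Coulomb branch [BFN], so it has symplectic singularities [W, Be]. In all types, a theorem of Ginzburg [Gi] implies that it is normal and of finite type.

**Results.** Let $r$ be the rank of $G$, $h$ its Coxeter number, and $\varpi_i$ its fundamental weights. For dominant $\lambda=\sum\lambda_i\varpi_i$, put $|\lambda|=\sum\lambda_i$ and $\operatorname{ht}\lambda=\langle\lambda,\rho^\vee\rangle$. The Feigin–Frenkel centre gives a decomposition
$$\mathbf V_b=\bigoplus_{\lambda}\bigoplus_{n\ge0}\mathbf V_b^{\lambda,n},$$
where $\mathbf V_b^{\lambda,n}$ has conformal weight $(b-2)\operatorname{ht}\lambda+n$ (see §3). Put
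$$Q_i=\mathbf V_b^{\varpi_i,0},\qquad n_0=2h(b-2)\operatorname{ht}\rho .$$

**Theorem 1.** *For every $G$ and $b\ge3$, the vertex algebra $\mathbf V_b$ is strongly generated by the currents, the spaces $Q_1,\dots,Q_r$, and the finite-dimensional spaces $\mathbf V_b^{\lambda,n}$ with $n\le n_0$ and $|\lambda|\le hn$. Moreover, $R_{\mathbf V_b}$ is a finite module over the subalgebra generated by the currents and the $Q_i$.*

**Theorem 2.** *For every $G$ and $b\ge 3$, the variety $\mathcal M_b$ has symplectic singularities. In particular, it has finitely many symplectic leaves.*

**Corollary 3.** *Every $\mathbf V_b$ with $b\ge3$ is quasi-lisse. When its weights are integers (for instance, when $b$ is even), its normalised character satisfies a modular linear differential equation.*

The corollary follows from the two theorems, Arakawa's isomorphism $X_{\mathbf V_b}\cong\mathcal M_b$, and the main theorem of [AK]. This is the only use we make of that isomorphism. We do not treat higher genus.

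The $T_N$ chiral algebra is $\mathbf V_3$ for $SL_N$. The generators conjectured in [LP] are the currents, the $Q_i$, and some $G^3$-invariant fields. They do not suffice.

**Theorem 4.** *For $G=SL_8$, the algebra $\mathbf V_3$ needs strong generators of weight $10$ in the same $G^3$-representation as $Q_4$, which has weight $8$.*

To prove Theorem 1, we show in §3 that inclusions between certain affine submodules pass from $\mathcal D$ to every $\mathbf V_b$. In §4 we prove the required inclusions in $\mathcal D$, by differentiating the Arkhipov–Gaitsgory bimodule structure with respect to the level.

## 2. Notation and quoted results

Write $\mathfrak g=\mathfrak n^-\oplus\mathfrak t\oplus\mathfrak n$, and let $d_1,\dots,d_r\le h$ be the degrees of the basic invariants. Let $E_\lambda$ be the irreducible $G$-module with highest vector $v_\lambda$, and let $v_\lambda^*\in E_\lambda^*=E_{\lambda^*}$ be the dual weight vector.

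For a Lie algebra $\mathfrak k$, put $\mathfrak k_{<0}=t^{-1}\mathfrak k[t^{-1}]$ and $y_n=yt^n$. For a vector $a$ of conformal weight $d$, put $a_m=a_{(m+d-1)}$.

Let $\mathrm{KL}$ be the category of graded $G[[t]]$-integrable modules at the critical level. Let $\mathbb V_\lambda\in\mathrm{KL}$ be the Weyl module induced from $E_\lambda$. Let $\mathsf H$ be principal Drinfeld–Sokolov reduction.

**(L) Li's filtration** [Li]. A vertex algebra has a decreasing filtration with $F^s=V$ for $s\le0$ and $F^1=V_{(-2)}V$. It satisfies $a_{(p)}F^s\subset F^{s-p-1}$ for all $p$, and $a_{(p)}F^s\subset F^{s-p}$ for $p\ge0$. If $V$ is positively graded, homogeneous lifts of generators of $R_V$ strongly generate $V$.

**(D) Chiral differential operators** [AG]. At level $\kappa$ they form a vertex algebra on the space $U(\mathfrak g_{<0})\otimes\mathcal O(G[[t]])$. It is nonnegatively graded, with weight zero part $\mathcal O(G)$. It contains commuting affine vertex algebras at levels $\kappa$ and $-\kappa-\kappa_0$, embedded by maps $\mathfrak l$ and $\mathfrak r$.

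Under $\mathfrak l$ it is induced from $\mathcal O(G[[t]])$. The two actions of $\mathfrak g[[t]]$ on $\mathcal O(G[[t]])$ come from right and left translations respectively. The formulas for the products and for $\mathfrak r$ are polynomial in $\kappa$.

**(Z1) The centre** (Feigin–Frenkel; see [F, Chapters 4, 6, 8]). The centre $\mathfrak Z$ of the completed enveloping algebra at level $\kappa_c$ is the algebra of functions on $\check{\mathfrak g}$-opers on the punctured disc. The canonical coordinates on opers are the modes $S_{i,m}$ of quasi-primary vectors $S_i\in U(\mathfrak g_{<0})^G$ of weight $d_i$. The commutator at level $\kappa_c+\hbar\kappa_0$, divided by $\hbar$, defines a Poisson bracket on $\mathfrak Z$.

For $u\in\mathfrak t^*((t))$, an element $z\in\mathfrak Z$ acts on the Wakimoto module $\mathrm{Wak}_u$ by its value $\hat z(u)$ on the oper $\partial_t+\check p-u$. Here $\check p$ is the sum of the negative simple root vectors of $\check{\mathfrak g}$. The map $z\mapsto\hat z$ is Poisson for the bracket
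$$\{\eta_m,\eta'_n\}=m\delta_{m+n,0}(\eta,\eta'),\qquad \eta_n(u)=\operatorname{Res}t^n\langle u,\eta\rangle\,dt\quad(\eta\in\mathfrak t),$$
where $(\,,)$ is a nonzero multiple of $\kappa_0$.

**(Z2) Weyl modules** [FG2, Theorem 1, Lemma 2, §5]. The centre surjects onto $\mathfrak z_\lambda=\operatorname{End}\mathbb V_\lambda$. The scalars by which the $S_{i,0}$ act determine $\lambda$. Restriction of $\hat z$ to $C_\lambda=\lambda/t+\mathfrak t^*[[t]]$ induces an injection
$$\mathfrak z_\lambda\hookrightarrow\mathcal O(C_\lambda)=U(\mathfrak t_{<0}),\qquad f\mapsto\hat f.$$
The Hilbert series of $\mathfrak z_\lambda$ is
$$\prod_{\alpha>0}\bigl(1-q^{\langle\lambda+\rho,\alpha^\vee\rangle}\bigr)\prod_{j\ge1}(1-q^j)^{-r}.$$

**(Z3) Reduction** [FG2, Theorem 2, Proposition 2]. The functor $\mathsf H$ is exact on $\mathrm{KL}$. The $\mathfrak z_\lambda$-module $\mathsf H(\mathbb V_\lambda)$ is free on the class of $v_\lambda$. The weight of this class is that of $v_\lambda$ minus $\operatorname{ht}\lambda$.

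**(S) Class S** [A]. The conformal vertex algebra $\mathbf V_b$ has $b$ commuting critical level current algebras and lies in $\mathrm{KL}$ for each of them. Their centres are identified, up to the Chevalley involution. We have
$$\mathbf V_2=\mathcal D,\qquad \mathsf H(\mathbf V_b)=\mathbf V_{b-1},$$
where $\mathsf H$ is applied to the last copy. These identifications respect gradings and the remaining currents. For $b\ge3$, the weights lie in $\frac12\mathbb Z_{\ge0}$, the weight spaces are finite-dimensional, and the weight zero space is $\mathbb C$.

When working in $\mathbf V_b$, we put $\mathfrak a=\mathfrak g^{\oplus b}$. A *submodule* means a graded submodule for all $b$ current algebras.

## 3. Reduction to the cylinder

Every finitely generated object of $\mathrm{KL}$ has a finite filtration by quotients of Weyl modules. Hence any $M\in\mathrm{KL}$ is a direct sum of *blocks* $M^\lambda$, the generalised eigenspaces of the $S_{i,0}$. On $M/\mathfrak g_{<0}M$ these operators act through the centre of $U(\mathfrak g)$. Thus $M^\lambda/\mathfrak g_{<0}M^\lambda$ is the $E_\lambda$-isotypic part of $M/\mathfrak g_{<0}M$.

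Define $\mathbf V_b^\lambda$ using the first copy. For every other copy it lies in block $\lambda$ or $\lambda^*$, and these have the same height. We have $\mathsf H(\mathbf V_b^\lambda)=\mathbf V_{b-1}^\lambda$.

A vector of weight $(b-2)\operatorname{ht}\lambda+n$ in a subquotient of $\mathbf V_b^\lambda$ is said to have *depth* $n$. Write $\mathbf V_b^{\lambda,n}$ for the depth $n$ part of $\mathbf V_b^\lambda$.

**Lemma 3.1.** *Let $b\ge3$, and let $M\ne0$ be a subquotient of $\mathbf V_b^\lambda$ with least depth $n$. Then $\mathsf H(M)$ has least depth $n$. The depth $n$ parts satisfy $M_n\cong\mathsf H(M)_n\otimes E_\mu$, where $\mu\in\{\lambda,\lambda^*\}$ is the block for the last copy.*

*Proof.* Let $N\in\mathrm{KL}$ lie in block $\mu$ and have weights at least $c$. Filter $N$ by the submodules generated by the vectors of weight at most $c'$. The successive quotients are quotients of sums of copies of $\mathbb V_\mu$, generated in weights at least $c$. By (Z3), $\mathsf H(N)$ has weights at least $c-\operatorname{ht}\lambda$.

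Apply this to the kernel and cokernel of the natural map
$$\operatorname{Hom}_G(E_\mu,M_n)\otimes\mathbb V_\mu\to M.$$
Both have depth greater than $n$. So after applying $\mathsf H$, the map is an isomorphism in depths at most $n$. Now use (Z3). ∎

Applying the lemma to the summands with a fixed depth modulo $\mathbb Z$ shows, by induction from $b=2$, that all depths are nonnegative integers.

A *word* is a nonempty sequence $w=((\mu_1,m_1),\dots,(\mu_k,m_k))$ of pairs consisting of a dominant weight and a nonnegative integer. Put $U_b(\mu,m)=\bigoplus_{n\le m}\mathbf V_b^{\mu,n}$, and define
$$U_b(w)=\operatorname{span}\{a^1_{(p_1)}\cdots a^{k-1}_{(p_{k-1})}a^k:\ a^j\in U_b(\mu_j,m_j),\ p_j\in\mathbb Z\}.$$
Let $M_b(w)$ be the submodule generated by $U_b(w)$. The commutator formula
$$[y_n,a_{(p)}]=\sum_{j\ge0}\binom nj(y_ja)_{(n+p-j)}$$
shows that $U_b(w)$ is $\mathfrak a[t]$-stable. Therefore
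$$M_b(w)=U(\mathfrak a_{<0})\,U_b(w).\tag{1}$$

Suppose $w$ is $(\mu,m)$ followed by a word $w'$. The same formula shows that modes of $U_b(\mu,m)$ send $M_b(w')$ into $M_b(w)$. The modes of $y_{-n}a$ are sums of products of a current mode and a mode of $a$. Hence
$$M_b(\mu,m)_{(p)}\,M_b(w')\subset M_b(w)\quad\text{for all }p.\tag{2}$$

**Proposition 3.2.** *Let $\Sigma$ be a set of words. If the inclusion*
$$U_b(\lambda,n)\subset\sum_{w\in\Sigma}M_b(w)$$
*holds for $b=2$, then it holds for every $b\ge2$.*

*Proof.* By exactness, $\mathsf H$ takes submodules of $\mathbf V_b$ to submodules of $\mathbf V_{b-1}$. We claim that
$$\mathsf H(M_b(w))\supset M_{b-1}(w).\tag{3}$$

For $w=(\mu,m)$, the quotient $\mathbf V_b^\mu/M_b(w)$ has all depths greater than $m$. By Lemma 3.1, so does its reduction. This proves (3) for one-letter words.

The products in $\mathsf H(\mathbf V_b)$ are induced from the complex $\mathbf V_b\otimes\Lambda$, where $\Lambda$ is the ghost algebra. By (2), a product of cocycles in $M_b(\mu,m)\otimes\Lambda$ and $M_b(w')\otimes\Lambda$ is a cocycle in $M_b(w)\otimes\Lambda$. Induction on the length of $w$ proves (3).

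Now let $N_b$ be the $\lambda$-block of $\mathbf V_b/\sum_{w\in\Sigma}M_b(w)$. By (3), $\mathsf H(N_b)$ is a quotient of $N_{b-1}$. If all depths of $N_{b-1}$ exceed $n$, Lemma 3.1 gives the same for $N_b$. ∎

## 4. Spanning results for chiral differential operators

In this section $b=2$, so depth equals weight. The first copy is $\mathfrak l$ and the second is $\mathfrak r$. Thus $\mathcal D^{\lambda,0}=E_\lambda\boxtimes E_\lambda^*\subset\mathcal O(G)$.

### 4.1. Functionals

Let $\theta$ be the anti-involution $y_n\mapsto-y_{-n}$. Let the second copy act on the graded dual of $\mathcal D^\lambda$ by $u\cdot\phi=\phi\circ\mathfrak r(\theta u)$. We extend functionals by zero on the other blocks.

**Lemma 4.1.** *The functionals in this graded dual that kill $\mathfrak l(\mathfrak g_{<0})\mathcal D^\lambda$ form the module $E_\lambda^*\otimes\mathbb V_\lambda$. Those that kill $\mathfrak a_{<0}\mathcal D^\lambda$ form its subspace $E_\lambda^*\otimes\mathfrak z_\lambda\otimes E_\lambda$.*

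*Proof.* By (D), $\mathcal D/\mathfrak l(\mathfrak g_{<0})\mathcal D=\mathcal O(G[[t]])$. Write $G[[t]]=G_1G$, where $G_1$ is the first congruence subgroup. The $E_\lambda$-isotypic part for right translations is $\mathcal O(G_1)\otimes\mathcal D^{\lambda,0}$.

The graded dual of $\mathcal O(G_1)$ is free of rank one over $U(t\mathfrak g[t])$. So, for the transposed action, our space of functionals is free over $U(\mathfrak g_{<0})$ on its degree zero part $E_\lambda^*\otimes E_\lambda$. This proves the first assertion.

The second subspace consists of the $t\mathfrak g[t]$-invariants. By (Z2),
$$\mathbb V_\lambda^{t\mathfrak g[t]}=\bigoplus_\mu\operatorname{Hom}(\mathbb V_\mu,\mathbb V_\lambda)\otimes E_\mu=\mathfrak z_\lambda\otimes E_\lambda.\qquad∎$$

### 4.2. Derivations of $\mathfrak z_\lambda$

**Lemma 4.2.** *For $m\ge1$, the bracket $\{S_{i,m},\cdot\}$ induces a derivation $\xi_{i,m}$ of $\mathfrak z_\lambda$ of degree $-m$. Let $k\ge0$. If $\xi_{i,m}f=0$ for all $i$ and all $m>k$, then $\hat f$ involves only the variables $\eta_{-n}$ with $n\le k$.*

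*Proof.* Let $\eta^1,\dots,\eta^r$ be an orthonormal basis of $\mathfrak t$, and give $\eta_n$ degree $-n$. The function $\partial\hat S_{i,m}/\partial\eta^a_n$ has degree $n-m$. Its restriction to $C_\lambda$ is therefore zero for $n<m$, and is a constant $B_m^{ia}$ for $n=m$. By (Z1), on $C_\lambda$ the bracket with $S_{i,m}$ is the vector field
$$m\sum_aB_m^{ia}\frac{\partial}{\partial\eta^a_{-m}}+\sum_{n>m}\sum_a n\,\frac{\partial\hat S_{i,m}}{\partial\eta^a_n}\,\frac{\partial}{\partial\eta^a_{-n}}.\tag{4}$$
This is tangent to $C_\lambda$, which proves the first assertion.

We claim that the matrix $B_m$ is invertible. Suppose $\gamma\in\mathfrak t^*$ is in its kernel. By homogeneity, changing $u=\lambda/t$ by $\epsilon\gamma t^{-m-1}$ then changes none of the $\hat S_{i,n}$ to first order. So this change is an infinitesimal gauge transformation:
$$\partial_tX+[\check p-\lambda/t,\,X]=\gamma t^{-m-1}\quad\text{for some }X\in\check{\mathfrak n}((t)).$$

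Taking a homogeneous component, we may assume that $X=\sum_{j\ge1}X_jt^{-m-j}$, with $X_j$ of height $j$. If $j$ is maximal with $X_j\ne0$, the height $j$ component of the equation reads
$$(m+j+\operatorname{ad}\lambda)X_j=0.$$
This is impossible, since $\operatorname{ad}\lambda$ has nonnegative eigenvalues on $\check{\mathfrak n}$. Hence $X=0$ and $\gamma=0$.

Finally, let $m$ be maximal such that $\hat f$ involves some $\eta^a_{-m}$. If $m>k$, then (4) and the invertibility of $B_m$ give $\partial\hat f/\partial\eta^a_{-m}=0$ for all $a$. This is a contradiction. ∎

### 4.3. Fields realising these derivations

The following construction underlies the renormalised enveloping algebra of Frenkel and Gaitsgory [FG1]. At the critical level, $\mathfrak r(S_i)=\mathfrak l(S_i')$ for a central vector $S_i'\in U(\mathfrak g_{<0})^G$. This is proved in [FG1], and is the case $b=2$ of the identification of centres in (S).

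Now let $\mathfrak r$ have level $\kappa_c+\hbar\kappa_0$, so that $\mathfrak l$ has level $\kappa_c-\hbar\kappa_0$. Define
$$W_i=\left.\frac{\mathfrak r(S_i)-\mathfrak l(S_i')}{\hbar}\right|_{\hbar=0}\in\mathcal D.$$
This vector is $G\times G$-invariant and has weight $d_i$. Since $\mathfrak l$ and $\mathfrak r$ commute for every $\hbar$,
$$[W_{i,m},\mathfrak r(z)]=\mathfrak r(\{S_{i,m},z\})\qquad(z\in\mathfrak Z).\tag{5}$$
The right side commutes with the centre. So the modes of $W_i$ preserve its generalised eigenspaces, that is, the blocks. In particular, $W_i\in\mathcal D^{0,d_i}$.

**Lemma 4.3.** *For $m\ge1$, the map $\phi\mapsto\phi\circ W_{i,-m}$ acts on $E_\lambda^*\otimes\mathfrak z_\lambda\otimes E_\lambda$ as $\pm1\otimes\xi_{i,m}\otimes1$.*

*Proof.* The map $\theta$ is an anti-involution at every level, so it reverses the Poisson bracket on homogeneous elements of $\mathfrak Z$. Since $S_i$ is quasi-primary, $\theta S_{i,-m}=(-1)^{d_i}S_{i,m}$.

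Let $\phi_0$ be a functional of degree zero. Then $\phi_0\circ W_{i,-m}=0$. For homogeneous $z\in\mathfrak Z$, equation (5) gives
$$(z\cdot\phi_0)\circ W_{i,-m}=\phi_0\circ\mathfrak r(\{\theta z,S_{i,-m}\})=(-1)^{d_i}\{S_{i,m},z\}\cdot\phi_0.\qquad∎$$

### 4.4. One correlation function

Put $c_\mu(g)=v_\mu^*(gv_\mu)$ and $\bar c_\mu(g)=c_\mu(g^{-1})$. Then $c_\mu\in\mathcal D^{\mu,0}$ and $c_\mu c_\nu=c_{\mu+\nu}$. The function $\bar c_\mu\in\mathcal D^{\mu^*,0}$ is a highest vector of weight $\mu$ for the second copy. Consider
$$\Theta(x)=\prod_{i=1}^r\prod_{j=1}^hY(\bar c_{\varpi_i},x_{ij})\;c_{\lambda+h\rho}.$$
This is a power series in the $x_{ij}$. Its coefficients lie in $U_2(w_\lambda)$, where the word $w_\lambda$ consists of $h$ copies of each $(\varpi_i^*,0)$, followed by $(\lambda+h\rho,0)$.

The next computation is the Bethe ansatz of [FFR] in the case with no Bethe roots.

**Lemma 4.4.** *There is a constant $C\ne0$ such that, for every $f\in\mathfrak z_\lambda$, the pairing $\langle v_\lambda^*\otimes fv_\lambda,\Theta(x)\rangle$ equals $C\hat f$ evaluated at*
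$$(\alpha_i^\vee)_{-n}=-\sum_{j=1}^hx_{ij}^n\qquad(n\ge1).$$

*Proof.* By the PBW theorem and weight considerations, there is $F\in U(\mathfrak t_{<0})$ with
$$fv_\lambda\equiv Fv_\lambda\pmod{\mathfrak n_{<0}\mathbb V_\lambda}.$$

We first check that $F=\hat f$. For $u\in C_\lambda$, take the standard map $\mathbb V_\lambda\to\mathrm{Wak}_u$ sending $v_\lambda$ to the vacuum, and then take the vacuum coefficient. The resulting functional kills $\mathfrak n_{<0}\mathbb V_\lambda$. Composing it with $\eta_{-n}$ multiplies it by $\eta_{-n}(u)$. Both facts hold because the $\beta\gamma$-parts of these operators raise degree. Its value on $fv_\lambda$ is thus both $\hat f(u)$ and $F(u)$.

Now put $\ell(\psi)=\langle v_\lambda^*\otimes\psi,\Theta(x)\rangle$ for $\psi\in\mathbb V_\lambda$. For $c\in\mathcal O(G)$ we have $[y_n,Y(c,x)]=x^nY(y_0c,x)$. Therefore, for $n\ge1$ and $e\in\mathfrak n$,
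$$\ell(e_{-n}\psi)=0,\qquad \ell((\alpha_i^\vee)_{-n}\psi)=-\sum_jx_{ij}^n\,\ell(\psi).$$
This proves the formula with $C=\ell(v_\lambda)$.

The constant $C$ is the coefficient of $c_\lambda$ in the Peter–Weyl expansion of $\bar c_{h\rho}c_{\lambda+h\rho}$. On the compact form $G_c$, the function $\bar c_\mu$ is the complex conjugate of $c_\mu$. By Schur orthogonality, $C$ is a positive multiple of
$$\int_{G_c}\bar c_\lambda\,\bar c_{h\rho}\,c_{\lambda+h\rho}=\int_{G_c}|c_{\lambda+h\rho}|^2>0.\qquad∎$$

### 4.5. The spanning results

**Proposition 4.5.** *Modulo $\mathfrak a_{<0}\mathcal D^\lambda$, the space $\mathcal D^{\lambda,n}$ is spanned by the spaces $W_{i,-m}\mathcal D^{\lambda,n-m}$ with $m>h$, together with the projection of $U_2(w_\lambda)$ to $\mathcal D^{\lambda,n}$.*

*Proof.* All these spaces are $G\times G$-stable. By Lemma 4.1, their common annihilator in the dual of $(\mathcal D^\lambda/\mathfrak a_{<0}\mathcal D^\lambda)_n$ has the form $E_\lambda^*\otimes K\otimes E_\lambda$ for some $K\subset\mathfrak z_\lambda$.

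Let $f\in K$. By Lemma 4.3, $\xi_{i,m}f=0$ for all $m>h$. By Lemma 4.2, $\hat f$ is a polynomial in the $(\alpha_i^\vee)_{-k}$ with $k\le h$. By Lemma 4.4, it vanishes when these variables are replaced by minus the first $h$ power sums of $x_{i1},\dots,x_{ih}$. Those power sums are algebraically independent. Hence $\hat f=0$, and $f=0$ by (Z2). ∎

**Proposition 4.6.** *If $|\lambda|>hn$, then $\mathcal D^{\lambda,n}\subset\mathfrak a_{<0}\mathcal D^\lambda+\sum_wM_2(w)$, where $w$ runs over the words*
$$((\varpi_{i_1},0),\dots,(\varpi_{i_k},0),(\nu,n)),\qquad k\ge1,\quad\varpi_{i_1}+\dots+\varpi_{i_k}+\nu=\lambda.\tag{6}$$

*Proof.* By Lemma 4.2 with $k=0$, every nonzero homogeneous element of $\mathfrak z_\lambda$ is sent to a nonzero constant by some product of the $\xi_{i,m}$. By Lemmas 4.1 and 4.3, $\mathcal D^{\lambda,n}$ is therefore spanned modulo $\mathfrak a_{<0}\mathcal D^\lambda$ by the spaces $A\mathcal D^{\lambda,0}$, where
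$$A=W_{j_1,-m_1}\cdots W_{j_s,-m_s},\qquad m_l\ge1,\quad\sum_l m_l=n.$$
Since $A$ commutes with $G\times G$, it suffices to treat the vector $Ac_\lambda$.

For $c\in\mathcal O(G)$ and $p\ge0$, the operator $c_{(p)}$ strictly lowers weight. So any $(h+1)$-fold commutator of a mode of $W_j$ with modes of such functions vanishes. As $s\le n$, any $(hn+1)$-fold commutator of $A$ with such modes vanishes.

Write $\lambda=\mu_1+\dots+\mu_N$ with each $\mu_j$ fundamental, so $N=|\lambda|>hn$. For $I\subset\{1,\dots,N\}$, put $\mu_I=\sum_{j\in I}\mu_j$. Apply the $N$-fold commutator of $A$ with the commuting operators $(c_{\mu_j})_{(-1)}$ to the vacuum. This gives
$$\sum_I(-1)^{|I|}\prod_{j\in I}(c_{\mu_j})_{(-1)}\;Ac_{\lambda-\mu_I}=0.$$
The term with $I=\emptyset$ is $Ac_\lambda$. Every other term lies in $U_2(w)$ for a word (6), because $A$ preserves blocks. ∎

## 5. Proof of Theorem 1

Fix $b\ge3$. Let $\mathcal I\subset R_{\mathbf V_b}$ be the ideal generated by the currents and the $Q_i$. Define the *cost* of a word $w=((\mu_j,m_j))_j$ by
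$$\operatorname{cost}(w)=\sum_j\bigl((b-2)\operatorname{ht}\mu_j+m_j\bigr).$$
For a weight $\delta$, let $\Sigma_\delta$ consist of the words of cost less than $\delta$, together with the words of cost $\delta$ whose first letter is some $(\varpi_i,0)$.

**Step 1: for $w\in\Sigma_\delta$, the weight $\delta$ part of $M_b(w)$ maps into $\mathcal I$.**

The space $\mathfrak a_{<0}\mathbf V_b$ maps into $\mathcal I$. By (1), it remains to consider a vector $v=a^1_{(p_1)}\cdots a^{k-1}_{(p_{k-1})}a^k\in U_b(w)$ of weight $\delta$, with each $a^j$ homogeneous. We have
$$\sum_j(-p_j-1)=\delta-\sum_j\operatorname{wt}a^j\ \ge\ \delta-\operatorname{cost}(w)\ \ge0.$$
By (L), $v\in F^1$ unless $\operatorname{cost}(w)=\delta$ and all $p_j=-1$. In that case the image of $v$ is a multiple of the image of $a^1\in Q_i$.

**Step 2: if $n>n_0$ or $|\lambda|>hn$, then**
$$U_2(\lambda,n)\subset\sum_{w\in\Sigma_\delta}M_2(w),\qquad\delta=(b-2)\operatorname{ht}\lambda+n.\tag{7}$$

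This is an inclusion in $\mathcal D$, but costs are computed with our fixed $b$.

For $n\ge1$, the word $(\lambda,n-1)$ has cost $\delta-1$. Its submodule contains all smaller depths and the depth $n$ part of $\mathfrak a_{<0}\mathcal D^\lambda$. For $n=0$ these spaces vanish. So we need only treat $\mathcal D^{\lambda,n}$ modulo $\mathfrak a_{<0}\mathcal D^\lambda$.

If $|\lambda|>hn$, apply Proposition 4.6: the words (6) belong to $\Sigma_\delta$.

If $n>n_0$, apply Proposition 4.5. For $h<m\le n$, the space $W_{i,-m}\mathcal D^{\lambda,n-m}$ lies in $U_2((0,d_i),(\lambda,n-m))$. This word has cost $\delta+d_i-m<\delta$. The projection of $U_2(w_\lambda)$ lies in $M_2(w_\lambda)$, and
$$\operatorname{cost}(w_\lambda)=(b-2)(\operatorname{ht}\lambda+2h\operatorname{ht}\rho)=\delta-n+n_0<\delta.$$
This proves (7).

**Step 3: conclusion.**

Proposition 3.2 transfers (7) to $\mathbf V_b$. By Step 1, $R_{\mathbf V_b}/\mathcal I$ is spanned by the images of the $\mathbf V_b^{\lambda,n}$ with $n\le n_0$ and $|\lambda|\le hn$. There are finitely many of these spaces, and each is finite-dimensional.

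The generators of $\mathcal I$ have positive weight. By induction on weight, the same spaces generate $R_{\mathbf V_b}$ as a module over the subalgebra generated by the currents and the $Q_i$. Strong generation follows from (L). ∎

## 6. Proof of Theorem 4

**Lemma 6.1.** *For $b\ge2$, the depth $n$ part of $\mathbf V_b^\lambda/\mathfrak a_{<0}\mathbf V_b^\lambda$ is a sum of $\dim(\mathfrak z_\lambda)_n$ copies of the irreducible $G^b$-module $\mathbf V_b^{\lambda,0}$.*

*Proof.* For $b=2$ this is Lemma 4.1. Put $N_b=M_b(\lambda,n-1)$, or $N_b=0$ if $n=0$. The space in question is the depth $n$ part of $\mathbf V_b^\lambda/N_b$, and this quotient has no smaller depths.

Filter $N_b$ by the submodules $M_b(\lambda,m)$. Each successive quotient is generated by its least depth. By (Z3), $\mathsf H(N_b)$ is therefore generated in depths less than $n$ under the first $b-1$ current algebras and the centre of the last. That centre acts through the first copy. Together with (3), this gives $\mathsf H(N_b)=N_{b-1}$. Now apply Lemma 3.1 to $\mathbf V_b^\lambda/N_b$ and induct on $b$. ∎

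Let $G=SL_8$ and $V=\mathbf V_3$. Let $C_1$ be the span of $\partial V$ and the products $a_{(-1)}c$ with $a,c$ of positive weight. Any homogeneous set of strong generators spans the positive weight part of $V/C_1$.

By (Z2), the Hilbert series of $\mathfrak z_0$ and $\mathfrak z_{\varpi_4}$ are
$$1+q^2+O(q^3)\qquad\text{and}\qquad1+q+3q^2+O(q^3).$$
Since $\operatorname{ht}\varpi_4=8$, the weight $10$ part $Y$ of $V^{\varpi_4}/\mathfrak a_{<0}V^{\varpi_4}$ is a sum of three copies of $Q_4$. We show that the projection of $C_1$ to $Y$ contains at most two.

The operator $\partial$ preserves $\mathfrak a_{<0}V$ and commutes with $G^3$. By Lemma 6.1 in depth one, it contributes at most one copy.

Now consider a product of $a\in V^\mu$ and $c\in V^\nu$ contributing to $Y$. The action of the centre of $G$ forces the classes of $\mu$ and $\nu$ in $\mathbb Z/8$ to sum to $4$. A dominant weight of class $l\in\{1,\dots,7\}$ has height at least $l(8-l)/2$. A nonzero one of class $0$ has height at least $7$. If both $\mu$ and $\nu$ are nonzero, these bounds give $\operatorname{ht}\mu+\operatorname{ht}\nu\ge11$, which is too large.

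The same estimate shows that $\varpi_4$ is the only dominant weight of class $4$ and height at most $10$, since any other is a sum of two nonzero dominant weights. By skew-symmetry modulo $\partial V$, we may thus assume that $c\in V^{\varpi_4}$ and that $a\in V^0$ has weight $1$ or $2$.

By Lemma 6.1, such vectors $a$ are spanned by elements of the current algebra and one invariant vector $L$ of weight $2$. The former give products in $\mathfrak a_{<0}V$. The latter contributes only $L_{(-1)}Q_4$, which is at most one copy.

Hence $V/C_1$ contains a copy of $Q_4$ in weight $10$. ∎

## 7. Proof of Theorem 2

Identify $\mathfrak g$ with $\mathfrak g^*$. Let $p$ be the sum of the negative simple root vectors, $\mathcal S$ the Kostant slice through $p$, and $J\to\mathcal S$ the centraliser group scheme. Let $J'$ be the kernel of the multiplication map $J\times_{\mathcal S}\dots\times_{\mathcal S}J\to J$, with $b$ factors. The Ginzburg–Kazhdan description of the Moore–Tachikawa variety (see [BFN, §5]) is
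$$\mathcal M^\circ=(G^b\times\mathcal S)/J',\qquad\mathcal M_b=\operatorname{Spec}\mathcal O(\mathcal M^\circ).$$
The variety $\mathcal M^\circ$ is smooth and quasi-affine. Its symplectic form $\omega$ pulls back to $d\sum_a(x,g_a^{-1}dg_a)$ on $G^b\times\mathcal S$.

By [Gi, Theorem 2.1.2(ii)], applied to the diagonal map $\check G\to\check G^{b-1}$, the ring $\mathcal O(\mathcal M^\circ)$ is a finitely generated normal domain. Thus $\mathcal M^\circ$ is open in $\mathcal M_b$. Its complement has codimension at least two, since both have the same functions. So $\omega$ extends to a symplectic form on the smooth locus, and its top power $\Omega$ trivialises the canonical sheaf.

For a divisorial valuation $v=\operatorname{ord}_E$, put $A(v)=\operatorname{ord}_E\Omega+1$. We shall prove that
$$A(v)>0\quad\text{whenever }v\ge0\text{ on }\mathcal O(\mathcal M_b).\tag{8}$$
This says that $\mathcal M_b$ has canonical singularities, so it is rational and Gorenstein. By Namikawa's criterion [N, Theorem 6], it then has symplectic singularities. Finiteness of the set of leaves follows from [K].

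As in Bellamy's argument for Coulomb branches [Be], we compare with an abelian model.

**The model.** Let $T'$ be the kernel of the multiplication map $T^b\to T$, and put $\Gamma=(N^-)^bT'$. Consider
$$P=T^*(G^b/\Gamma)=\{(g_a,x_a)\in(G\times\mathfrak b^-)^b:\ \text{all }x_a\text{ have the same }\mathfrak t\text{-part}\}/\Gamma.$$
It is a $T$-torsor over
$$X=\tilde{\mathfrak g}\times_{\mathfrak t}\dots\times_{\mathfrak t}\tilde{\mathfrak g},\qquad\tilde{\mathfrak g}=G\times^{B^-}\mathfrak b^-.$$
The variety $X$ is smooth, and it is proper over $\mathfrak g^b$.

By Kostant's theorem there is a morphism $n:\mathfrak t\to N$ with $\operatorname{Ad}_{n(y)}^{-1}(p+y)\in\mathcal S$. This identifies the finite cover $\widetilde{\mathcal M}=\mathcal M^\circ\times_{\mathcal S}\mathfrak t$ with $(G^b\times\mathfrak t)/J'$, where $J'$ is now formed from the centralisers of $p+y$. Since $p+y$ is a regular element of $\mathfrak b^-$, its centraliser lies in $B^-$. We therefore have a morphism
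$$\pi:\widetilde{\mathcal M}\to P,\qquad((g_a),y)\mapsto(g_a,p+y)_a.$$

For regular $y$, the group $N^-$ acts simply transitively on $y+\mathfrak n^-$. So over $\mathfrak t^{\rm reg}$, both spaces are $G^b/T'\times\mathfrak t^{\rm reg}$ and $\pi$ is an isomorphism.

The change of coordinates by $n(y)$ alters the one-form $\sum_a(x,g_a^{-1}dg_a)$ by $b\,(p,dn\,n^{-1})$. This form is closed, because $(p,\cdot)$ is a character of $\mathfrak n$. Thus $\pi$ pulls the canonical symplectic form of $P$ back to $\omega$.

Let $v$ be as in (8), and extend it to the finite field extension $\mathbb C(\widetilde{\mathcal M})=\mathbb C(P)$. After normalisation, this multiplies $A(v)$ by the ramification index. The extension is nonnegative on $\mathcal O(\widetilde{\mathcal M})$, which is integral over $\mathcal O(\mathcal M_b)$, and hence on $\mathcal O(P)$. It therefore suffices to prove (8) for $P$.

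**The estimate on $P$.** Let $v$ be a divisorial valuation that is nonnegative on $\mathcal O(P)$. By properness, $v$ has a centre on $X$. For each $i$, consider the functions
$$\prod_{a=1}^bv_{\varpi_i}^*(g_a^{-1}u_a),\qquad u_a\in E_{\varpi_i}.$$
They are regular on $P$, have $T$-weight $-\varpi_i$, and have no common zero. Choose one of them, $q_i$, that does not vanish over the generic point of the centre of $v$.

Over a neighbourhood $U\subset X$ of that point, $q_1,\dots,q_r$ identify $P$ with $U\times\mathbb G_m^r$. Since $v(q_i)\ge0$, the valuation has a centre on $U\times\mathbb A^r$. The form $\Omega$ is $T$-invariant and nowhere zero on $P$, so
$$\Omega=\Omega_U\wedge\frac{dq_1}{q_1}\wedge\dots\wedge\frac{dq_r}{q_r}$$
with $\Omega_U$ nowhere zero.

Thus $A(v)$ is the log discrepancy of $v$ for the simple normal crossing pair $(U\times\mathbb A^r,\sum_i\{q_i=0\})$. It is nonnegative, and can vanish only if the centre of $v$ is a stratum of the boundary. In that case $v$ is zero on $\mathbb C(X)^\times$, and $v(q_i)>0$ for some $i$.

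We exclude this case. The function $\prod_ac_{\varpi_i}(g_a)$ on $G^b/T'\times\mathfrak t^{\rm reg}$ has $T$-weight $+\varpi_i$. After multiplication by a power of $\prod_{\alpha>0}\alpha(y)$, it extends to a nonzero function $q_i'\in\mathcal O(P)$. The product $q_iq_i'$ is $T$-invariant, so it lies in $\mathbb C(X)^\times$. Hence $v(q_i')=-v(q_i)<0$, a contradiction. This proves (8) and Theorem 2. ∎
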